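\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}

\newcommand{\CCC}{\mathcal{C}}
\newcommand{\EEE}{\mathcal{E}}
\newcommand{\NNN}{\mathcal{N}}
\newcommand{\SSS}{\mathcal{S}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\cc}{\mathbf{c}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\bl}{\mathbf{l}}
\newcommand{\zigzag}{\mathrm{zigzag}}
\newcommand{\Hilb}{\mathrm{Hilb}}
\newcommand{\TW}{\mathrm{TW}_2}

\begin{document}

\title{Zigzags, random contingency tables, and the Tracy--Widom law}
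\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be a uniformly random nonnegative integer matrix with prescribed row and column sums, and let $\zigzag(A)$ be the largest sum of its entries along a southeast path. Oh and Rhoades showed that this statistic gives the Hilbert series of a graded ring and asked for its limiting distribution. We prove that the limit is the GUE Tracy--Widom law whenever the entries of Barvinok's typical table are comparable and no single row or column dominates the fluctuations. Under the same hypotheses, the top rows of the RSK shape converge to the Airy point process. We deduce Tracy--Widom fluctuations for $k\times k$ magic squares with an arbitrary line sum $d=d(k)$, for uniformly random doubly stochastic matrices, and for multiset permutations. The proof combines a positive expansion of the Laplace transforms of the shape with an estimate, uniform in the density, for the probability that $A$ contains a given subtable.
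\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $\alpha=(\alpha_1,\dots,\alpha_k)$ and $\beta=(\beta_1,\dots,\beta_p)$ be sequences of positive integers with the same sum $n$. Write $\CCC_{\alpha,\beta}$ for the set of \emph{contingency tables} with these margins, that is, the $k\times p$ matrices over $\ZZ_{\ge0}$ with row sums $\alpha$ and column sums $\beta$. For a matrix $A$, let $\zigzag(A)$ be the largest sum of entries along a path of south and east steps from $(1,1)$ to $(k,p)$. For example,
\[
\zigzag\begin{pmatrix}\underline{\mathbf 1}&0&3\\ \underline{\mathbf 2}&\underline{\mathbf 2}&0\\ 1&\underline{\mathbf 2}&\underline{\mathbf 1}\end{pmatrix}=8 .
\]
This number is the last passage time of $A$. It equals the first part of the shape $\lambda(A)$ attached to $A$ by the RSK correspondence.

Oh and Rhoades \cite{OR} proved that the orbit harmonics ring $R_{\alpha,\beta}$ of the locus $\CCC_{\alpha,\beta}$ satisfies
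\begin{equation}\label{eq:hilb}
\Hilb(R_{\alpha,\beta};q)=\sum_{A\in\CCC_{\alpha,\beta}}q^{\,n-\zigzag(A)}=\sum_{\lambda\vdash n}K_{\lambda,\alpha}K_{\lambda,\beta}\,q^{\,n-\lambda_1},
\end{equation}
where $K_{\lambda,\alpha}$ is a Kostka number. For $\alpha=\beta=(1^n)$, the theorem of Baik, Deift, and Johansson \cite{BDJ} says that the limit law of $\zigzag(A)$ is the GUE Tracy--Widom distribution $\TW$. Oh and Rhoades asked \cite[Sec.~7.3]{OR} what happens for other margins, and proposed $\alpha=\beta=(d,\dots,d,d')$ with $d$ fixed and $0\le d'<d$ as a first case. We answer their question for a class of margins which extends from permutation matrices to tables with very large entries.

The centering and scaling come from Barvinok's \emph{typical table} \cite{Barvinok}. Put $Z(u):=u/(1-u)$. The typical table is the unique real matrix with margins $\alpha,\beta$ of the form $z_{ij}=Z(x_iy_j)$, where $x_i,y_j>0$ and $x_iy_j<1$. We are free to replace $(x_i,y_j)$ by $(cx_i,y_j/c)$. By monotonicity in $c$, there is exactly one choice for which all $x_i,y_j<1$ and the numbers $\xi_i:=Z(x_i)$ and $\eta_j:=Z(y_j)$ satisfy
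\begin{equation}\label{eq:gauge}
\sum_{i}\xi_i(1+\xi_i)=\sum_j\eta_j(1+\eta_j)=:W .
\end{equation}

\begin{defn}\label{def:main}
The \emph{density} of $(\alpha,\beta)$ is $\zeta:=n/(kp)$. The margins are \emph{$K$-smooth} if $\zeta/K\le z_{ij}\le K\zeta$ for all $i,j$. Define $\mu,\sigma,M>0$ by
\[
\mu:=\sum_i\xi_i+\sum_j\eta_j,\qquad
\sigma^3:=W+\sum_i\xi_i^2(1+\xi_i)+\sum_j\eta_j^2(1+\eta_j),\qquad
M:=1+\max_{i,j}\{\xi_i,\eta_j\}.
\]
A sequence of margins with $n\to\infty$ is \emph{admissible} if it is $K$-smooth for a fixed $K$ and $M\log n=o(\sigma)$.
\end{defn}

The last condition says that the contribution of any one row or column to $\mu$ is small compared with $\sigma$. Some condition of this kind is needed: for $\alpha=\beta=(d,d)$, the zigzag number is uniform on $\{d,\dots,2d\}$.

Our main result (Theorem~\ref{thm:main}) is that for admissible margins and a uniformly random $A\in\CCC_{\alpha,\beta}$,
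\begin{equation}\label{eq:intro-main}
\frac{\zigzag(A)-\mu}{\sigma}\ \Longrightarrow\ \TW .
\end{equation}
More generally, the numbers $(\lambda_i(A)-\mu)/\sigma$ converge jointly to the Airy point process. Neither the density nor the ratio $k/p$ has to be bounded above or below. Proposition~\ref{prop:criterion} gives a sufficient condition for admissibility which can be read directly from $\alpha$ and $\beta$. It covers the family proposed in \cite{OR}.

For $k\times k$ magic squares, that is, tables with all line sums equal to $d$, no restriction on $d$ remains. We prove (Corollary~\ref{cor:magic}) that for \emph{every} sequence $d=d(k)\ge1$,
\begin{equation}\label{eq:intro-magic}
\frac{\zigzag(A)-2d-2\sqrt{d(k+d)}}{k^{-2/3}\,\big(d(k+d)\big)^{1/6}\,\big(\sqrt d+\sqrt{k+d}\big)^{4/3}}\ \Longrightarrow\ \TW\qquad\text{as }k\to\infty .
\end{equation}
The case $d=1$ is the theorem of \cite{BDJ}. At the other extreme, a uniformly random $k\times k$ doubly stochastic matrix $D$ satisfies
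\begin{equation}\label{eq:intro-birkhoff}
2^{-4/3}k^{2/3}\big(\zigzag(D)-4\big)\ \Longrightarrow\ \TW .
\end{equation}

For matrices with independent geometric entries, Tracy--Widom fluctuations go back to Johansson \cite{JohShape}. The shape then follows a Schur measure, which is determinantal \cite{OkWedge}. A uniform contingency table is such a matrix conditioned on $k+p-1$ linear equations, and the difficulty lies in this conditioning. Comparisons with the independent model have been developed by Barvinok \cite{Barvinok}, Chatterjee--Diaconis--Sly \cite{CDS}, and Lyu--Mukherjee \cite{LyuM}. The transference principle of \cite{LyuM} loses a factor $\exp(O((k+p)\log(k+p)))$, so it controls very rare events but not fluctuations. For multiset permutations, where $\beta=(1^n)$, Gerin \cite{Gerin} found the first-order asymptotics and asked about fluctuations. Corollary~\ref{cor:examples} determines them for weakly increasing subsequences. Tracy--Widom limits are also known in related models with one family of constraints, namely sample correlation matrices \cite{BPZ,PY} and tensor products of unitary group representations \cite{Ahn}. Apart from permutation matrices, we know of no earlier limit law for $\zigzag(A)$ on $\CCC_{\alpha,\beta}$ with $k,p\to\infty$.

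Like \cite{Soshnikov,OkPerm,Ahn}, we study the edge through Laplace transforms, and we compute these with the difference operators of \cite{BC,Aggarwal}. Our starting observation is that the resulting power series has nonnegative coefficients. Fixing the margins therefore turns it into a positive combination of probabilities $\PP(A\ge B)$, where the inequality is entrywise. We estimate these probabilities using the recent log-concavity theorem of Leake and Mohammadi Yekta \cite{LMY}. For sparse or very rectangular tables, the errors in this estimate are too large to be applied to every entry of $B$. We get around this by regrouping most entries into factors which the row sums of $A$ determine. The outcome is that all admissible sequences have the same limit. We identify that limit from the known case of permutations.

In {\bf Section~\ref{sec:background}} we collect the results we use. {\bf Section~\ref{sec:subtable}} estimates $\PP(A\ge B)$, and {\bf Section~\ref{sec:strands}} carries out the regrouping. The main theorem is proved in {\bf Section~\ref{sec:airy}} and specialized in {\bf Section~\ref{sec:explicit}}. {\bf Section~\ref{sec:future}} lists open problems.

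\section{Background}\label{sec:background}

The letters $C,c$ denote positive constants which may change from line to line. They, and the constants in $O(\cdot)$ and $\asymp$, depend only on $K$. In Section~\ref{sec:airy} they may also depend on the fixed numbers $t_1,\dots,t_m$.

\subsection{The Airy point process}
By RSK, a uniform $A\in\CCC_{\alpha,\beta}$ has shape $\lambda$ with probability $K_{\lambda,\alpha}K_{\lambda,\beta}/\#\CCC_{\alpha,\beta}$. This law is symmetric in $\alpha$ and $\beta$.

Let $\mathfrak a_1>\mathfrak a_2>\cdots$ be the Airy point process, so that $\mathfrak a_1$ has law $\TW$. The number of its points in a half-line $(s,\infty)$ is distributed as a sum of independent Bernoulli variables with finite total mean. It therefore has all exponential moments.

\begin{theorem}[\cite{BOO,JohPlanch,OkPerm}]\label{thm:plancherel}
If $\alpha=\beta=(1^n)$, then $\big(n^{-1/6}(\lambda_i(A)-2\sqrt n)\big)_{i\ge1}$ converges to $(\mathfrak a_i)_{i\ge1}$ in finite-dimensional distributions.
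\end{theorem}

\subsection{Counting tables}
A vector $v=(\gamma,\gamma')\in\mathbb R^k\times\mathbb R^p$ is \emph{balanced} if $\sum_i\gamma_i=\sum_j\gamma'_j$. The row and column sums of a matrix $B$ form a balanced vector $\partial B$. Let $E_{ij}$ be the matrix unit and put $\ee_{ij}:=\partial E_{ij}$. Inequalities and absolute values of vectors and matrices are taken entrywise.

Let $T(\bb)$ be the number of tables with margins $\bb=(\alpha,\beta)$, and put $f:=\log T$. We have $T(\bb)>0$ for every nonnegative balanced integer vector $\bb$. If $A$ is uniform with margins $\bb$ and $B$ is a $\ZZ_{\ge0}$-matrix, then
\begin{equation}\label{eq:subtable}
\PP(A\ge B)=T(\bb-\partial B)/T(\bb).
\end{equation}

The typical table maximizes $\sum_{i,j}\big[(z_{ij}+1)\log(z_{ij}+1)-z_{ij}\log z_{ij}\big]$ among nonnegative real matrices with margins $\bb$; see \cite{Barvinok}. Write $g(\bb)$ for the maximum. Put
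\[
u_{ij}:=x_iy_j,\qquad u^v:=\prod_ix_i^{\gamma_i}\prod_jy_j^{\gamma_j'},\qquad u^B:=u^{\partial B}.
\]
The function being maximized is concave, and its gradient at the typical table is $(-\log u_{ij})$. Hence
\begin{equation}\label{eq:tangent}
g(\bb-v)\le g(\bb)+\log u^v .
\end{equation}

\subsection{Log-concavity}
The next theorem is due to Leake and Mohammadi Yekta. Since it is recent, we include a version of their pairing argument, which has an antecedent in \cite{CI}.

\begin{theorem}[\cite{LMY}]\label{thm:lines}
For balanced integer vectors $\bb,v$ we have $T(\bb)^2\ge T(\bb+v)T(\bb-v)$. Thus $f$ is concave along every lattice line.
\end{theorem}

\begin{proof}
For a finite box $\Omega$ of integer matrices, let $N_\Omega(v)$ count its elements with margins $\bb+v$. We show $N_\Omega(0)^2\ge N_\Omega(v)N_\Omega(-v)$ by induction on $\#\Omega$. Sorting pairs of matrices by their sum $S$ gives
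\[
N_\Omega(0)^2-N_\Omega(v)N_\Omega(-v)=\sum_{\partial S=2\bb}\big(N_{\Omega_S}(0)-N_{\Omega_S}(v)\big),\qquad \Omega_S:=\Omega\cap(S-\Omega).
\]
Since $N_{\Omega_S}(v)=N_{\Omega_S}(-v)$, each term with $\Omega_S\ne\Omega$ is nonnegative by induction. At most one $S$ has $\Omega_S=\Omega$. If there is one, then $N_0:=N_\Omega(0)$ and $N_1:=N_\Omega(\pm v)$ satisfy $N_0^2-N_1^2\ge N_0-N_1$. The matrix $S/2$ lies in the convex hull of $\Omega$ and has margins $\bb$, so $N_0\ge1$ by integrality of network flows. It follows that $N_0\ge N_1$.
\end{proof}

Let $P$ be a log-concave probability distribution on $\ZZ$ with mean $a$ and standard deviation $s\ge C$. We will use the bounds
\begin{equation}\label{eq:logconcave}
\max P\le C/s,\qquad P(j)\ge c/s\quad\text{for }|j-a|\le cs .
\end{equation}
The first is \cite[Thm.~1.1]{BMM}. It implies that the positive and negative parts of the deviation from $a$, which have equal means, have mean at least $cs$. Deviations larger than $C's$ contribute at most $s/C'$ to these means. So on each side of $a$ there is a point at distance at least $cs$ with mass at least $c/s$, and unimodality gives the second bound. If $a\in\ZZ$, then \eqref{eq:logconcave} and concavity of $\log P$ give
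\begin{equation}\label{eq:slope}
P(a+t)/P(a)=1+O(|t|/s)\qquad\text{for }|t|\le cs.
\end{equation}

\subsection{Difference operators}
For a partition $\lambda$ and $\epsilon>0$, put
\[
\EEE_\epsilon(\lambda):=(1-e^{-\epsilon})\sum_{i\ge1}e^{\epsilon(\lambda_i-i+1)} .
\]
Fix $\epsilon_1,\dots,\epsilon_m>0$ and variables $X_i,Y_j,w_a$. For $1\le a\le m$ and $a<a'\le m$, define
\[
F_a:=\prod_{i=1}^k\frac{1-e^{-\epsilon_a}X_iw_a}{1-X_iw_a}\prod_{j=1}^p\frac{1-Y_j/w_a}{1-e^{\epsilon_a}Y_j/w_a},\qquad
G_{a,a'}:=\frac{(1-w)(1-e^{\epsilon_{a'}-\epsilon_a}w)}{(1-e^{-\epsilon_a}w)(1-e^{\epsilon_{a'}}w)}\bigg|_{w=w_a/w_{a'}} .
\]
Expand $\prod_aF_a\prod_{a<a'}G_{a,a'}$ in nonnegative powers of the $X_i$, $Y_j$, and $w_a/w_{a'}$. Let $\Phi(X,Y)$ be its constant term in $w_1,\dots,w_m$. For fixed margins $\bb$, define a linear functional on power series by
\[
\langle X^\gamma Y^{\gamma'}\rangle:=T\big(\bb-(\gamma,\gamma')\big)/T(\bb).
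\]

\begin{proposition}\label{prop:moments}
If $A$ is uniform with margins $\bb$, then $\EE\prod_a\EEE_{\epsilon_a}(\lambda(A))=\langle\Phi\rangle$.
\end{proposition}

\begin{proof}
We recall the standard computation \cite{BC,Aggarwal}. Let $q=e^{-\epsilon}$ and let $\mathsf T_i$ substitute $X_i/q$ for $X_i$. By the bialternant formula, the Schur polynomial $s_\lambda(X_1,\dots,X_k)$ is an eigenfunction of
\[
\mathsf D_\epsilon:=q^k+(1-q)\sum_i\prod_{l\ne i}\frac{X_i-qX_l}{X_i-X_l}\,\mathsf T_i
\]
with eigenvalue $\EEE_\epsilon(\lambda)$. Let $\varphi$ be analytic and nonzero near $0$. Taking residues at $w=1/X_i$ and $w=\infty$ shows that $\mathsf D_\epsilon$ multiplies $\prod_i\varphi(X_i)$ by
\[
\oint\prod_i\frac{1-qX_iw}{1-X_iw}\cdot\frac{\varphi(1/(qw))}{\varphi(1/w)}\,\frac{dw}{2\pi\mathrm i\,w},
\]
where the contour is a fixed large circle and the $X_i$ are small. Applying $\mathsf D_{\epsilon_1},\dots,\mathsf D_{\epsilon_m}$ in turn to the Cauchy identity gives
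\[
\sum_\lambda\prod_a\EEE_{\epsilon_a}(\lambda)\,s_\lambda(X)s_\lambda(Y)=\Phi(X,Y)\prod_{i,j}(1-X_iY_j)^{-1}.
\]
Now take the coefficient of $X^\alpha Y^\beta$ and divide by $T(\bb)$.
\end{proof}

\section{Subtable probabilities}\label{sec:subtable}

If the entries of $A$ were independent and geometric with means $z_{ij}$, we would have $\PP(A\ge B)=u^B$. This section bounds the error in that approximation. Later sections use only the notation below and Theorem~\ref{thm:subtable}. For smooth margins with $k\asymp p$ and $\zeta\ge c$, Barvinok and Hartigan \cite{BH} have an asymptotic formula for $T$ itself. To reach all densities we study ratios of nearby values of $T$, as Liebenau and Wormald \cite{LW} do for graphs.

Fix $K$-smooth margins $\bb$ and put
\[
r:=\min(k,p),\qquad h:=1+\lfloor\zeta/(4K)\rfloor,\qquad \delta:=\frac h{r\zeta}.
\]
Thus $h\asymp1+\zeta$ is the size of a typical nonzero entry, and
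\begin{equation}\label{eq:u-size}
u_{ij}\asymp\zeta/h,\qquad 1-u_{ij}\asymp1/h .
\end{equation}
Every coordinate of $\bb$ is at least $h/(K\delta)$. Since $r\zeta\ge1$, we have $\delta\le 1/(r\zeta)+1/r\le2$. Comparing $\zeta$ with $r^{-1/2}$ shows that
\begin{equation}\label{eq:dichotomy}
\text{either}\quad\delta\le2r^{-1/2},\qquad\text{or}\quad h=1\text{ and all }u_{ij}\le Kr^{-1/2}.
\end{equation}
For a vector or matrix $v$, put $\|v\|:=\sum_l\lceil|v_l|/h\rceil$. For a balanced vector $v=(\gamma,\gamma')$, put
\[
Q(v):=\frac1{p\zeta h}\sum_i\gamma_i^2+\frac1{k\zeta h}\sum_j(\gamma'_j)^2 .
\]
Let $\NNN(\theta)$ be the set of balanced integer vectors $\bb'$ with $|\bb'-\bb|\le\theta\bb$. \emph{In Lemmas~\ref{lem:two-lines}--\ref{lem:one-step} we assume $\delta\le\delta_0$, where $\delta_0=\delta_0(K)$ is sufficiently small.}

\subsection{Second differences}
Theorem~\ref{thm:lines} gives the sign of the second differences of $f$. We now bound their size.

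\begin{lemma}\label{lem:two-lines}
Let $\ee$ be of the form $\ee_{ij}-\ee_{i'j}$ or $\ee_{ij}-\ee_{ij'}$. For $\bb'\in\NNN(1/2)$ and integers $|t|\le2h$,
\[
|f(\bb'+t\ee)-f(\bb')|\le C\qquad\text{and}\qquad 0\le2f(\bb')-f(\bb'+t\ee)-f(\bb'-t\ee)\le C\delta .
\]
\end{lemma}

\begin{proof}
By symmetry, assume that $\ee$ moves mass from row $i'$ to row $i$ and that $a:=\alpha'_i\le\alpha'_{i'}$. Sort tables by the sum $\cc=(c_1,\dots,c_p)$ of these two rows. This gives $T(\bb'+t\ee)=\sum_\cc\omega(\cc)N_\cc(a+t)$, where $\omega(\cc)\ge0$ does not depend on $t$ and $N_\cc(a)$ counts integer vectors between $0$ and $\cc$ with sum $a$.

Fix $\cc$. Let $U_j$ be independent, with $\PP(U_j=l)$ proportional to $\vartheta^l$ for $0\le l\le c_j$. Choose $\vartheta\in(0,1]$ so that the means $m_j$ add up to $a$. The law $P$ of $\sum_jU_j$ is log-concave, and
\[
N_\cc(a+t)/N_\cc(a)=\vartheta^{-t}P(a+t)/P(a).
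\]
Each $m_j$ is at most $Z(\vartheta)$, and at most $\min(p,Ca)$ of them are nonzero. Since $a\asymp p\zeta$, we get $1/\vartheta-1\le C/h$, and so $\vartheta^{-t}\asymp1$.

A decreasing distribution on $\ZZ_{\ge0}$ is a mixture of uniform distributions on intervals $\{0,\dots,l\}$. This gives $\operatorname{Var}U_j\ge m_j(1+m_j)/3$. The variance $s^2$ of $P$ is therefore at least $(a+a^2/p)/3\ge cah$, so $h/s\le C\sqrt\delta$. Write $P(a\pm t)=(1+\rho_\pm)P(a)$. By \eqref{eq:slope} we have $\rho_\pm=O(h/s)=O(\sqrt\delta)$. This proves the first claim.

Next we show that $\rho_++\rho_-=O(\delta)$. Order the $U_j$ by decreasing variance. If $m_1+m_2\ge a/2$, then $s\ge ca$ and $\rho_\pm=O(h/a)=O(\delta)$. Otherwise $\sum_{j\ge3}\operatorname{Var}U_j\ge cah$. Grouping the $U_j$ by $j$ modulo $3$ then gives $P=P_1*P_2*P_3$, where $P_1$ has variance at least $s^2/3$ and $P_2,P_3$ have variance at least $cah$. By unimodality and \eqref{eq:logconcave}, a shift by $t$ changes $P_2$ and $P_3$ by $O(h/\sqrt{ah})$ in $\ell^1$. Therefore
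\[
|P(a+t)-2P(a)+P(a-t)|\le\frac Cs\cdot\frac ha\le C\delta P(a).
\]
In both cases $N_\cc(a+t)N_\cc(a-t)\ge(1-C\delta)N_\cc(a)^2$. Summing over $\cc$ with the Cauchy--Schwarz inequality gives the upper bound in the second claim. The lower bound is Theorem~\ref{thm:lines}.
\end{proof}

The next lemma treats directions which involve both rows and columns.

\begin{lemma}\label{lem:mixed}
Let $\bb'\in\NNN(1/4)$ and put $\ell_{ij}:=f(\bb'-h\ee_{ij})-f(\bb')$. For all indices,
\begin{enumerate}
\item $\ell_{ij}+\ell_{i'j'}-\ell_{ij'}-\ell_{i'j}=O(\delta)$, and
\item $0\le2f(\bb'-h\ee_{ij})-f(\bb')-f(\bb'-2h\ee_{ij})\le C\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), consider the function
\[
(s,t)\mapsto f\big(\bb'-h\ee_{ij}+sh(\ee_{ij}-\ee_{i'j})+th(\ee_{ij}-\ee_{ij'})\big)\qquad\text{on }\{-1,0,1\}^2 .
\]
By Lemma~\ref{lem:two-lines}, it is within $O(\delta)$ of the polynomial $c_0+c_1s+c_2t+c_3st$ which agrees with it on $\{0,1\}^2$. The quantity in (1) is $c_3$. Concavity along the two diagonals gives $\pm c_3\le C\delta$.

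For (2), fix $i$ and call the middle expression $\kappa_j$. It is nonnegative by Theorem~\ref{thm:lines}. Let $A$ be uniform with margins $\bb'$ and put $P_j:=\PP(A_{ij}\ge h)$. By concavity, $\PP(A_{ij}\ge lh)\le P_j^l$, so $\EE A_{ij}\le h-1+hZ(P_j)$. Some $j$ has $\EE A_{ij}\ge\zeta/(2K)$, and hence $P_j\ge c\zeta/h$. By the first claim of Lemma~\ref{lem:two-lines}, such a bound holds for all $j$. Thus $N:=\#\{j:A_{ij}\ge h\}$ has $\EE N\ge c/\delta$.

For $j\ne j'$, the second claim of Lemma~\ref{lem:two-lines} gives
\[
\PP(A_{ij}\ge h,\ A_{ij'}\ge h)\le e^{C\delta}\sqrt{\PP(A_{ij}\ge2h)\,\PP(A_{ij'}\ge2h)}=P_jP_{j'}\,e^{C\delta-(\kappa_j+\kappa_{j'})/2}.
\]
The inequality $(\EE N)^2\le\EE N^2$ now yields $1\le1/\EE N+e^{C\delta-\min_j\kappa_j}$. So $\kappa_j\le C\delta$ for some $j$.

Let $j'$ be any other column and put $\ee^*:=2\ee_{ij}-\ee_{ij'}$. Lemma~\ref{lem:two-lines} gives
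\[
f(\bb'-lh\ee_{ij'})+f(\bb'-lh\ee^*)=2f(\bb'-lh\ee_{ij})+O(\delta)\qquad\text{for }l=0,1,2.
\]
Take the second difference in $l$. Since $f$ is concave in the direction $\ee^*$, we get $\kappa_{j'}\le2\kappa_j+O(\delta)$.
\end{proof}

\subsection{A maximum principle}
We need a stability property of the equations defining the typical table. Let $(u'_{ij})$ satisfy $\zeta/(2K)\le Z(u'_{ij})\le2K\zeta$, and put
\[
\phi_{ij}(s):=\big(Z(u'_{ij}e^{s/h})-Z(u'_{ij})\big)/\zeta .
\]
There is $s_0=s_0(K)>0$ such that $1-u'_{ij}e^{s/h}\asymp1/h$ and $\phi_{ij}'(s)\asymp1$ for $|s|\le2s_0$.

\begin{lemma}\label{lem:max}
Let $\pi_1,\dots,\pi_k,\pi'_1,\dots,\pi'_p$ be real numbers. Let $(D_{ij})$ be a real matrix whose row and column averages lie in $[-\varepsilon,\varepsilon]$. Suppose that for all $|s|\le s_0$,
\[
\pi_i-\pi'_j\ge s\ \text{ implies }\ D_{ij}\ge\phi_{ij}(s)-\varepsilon,\qquad
\pi_i-\pi'_j\le s\ \text{ implies }\ D_{ij}\le\phi_{ij}(s)+\varepsilon .
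\]
If $\varepsilon\le c$, then $|\pi_i-\pi'_j|\le C\varepsilon$ for all $i,j$.
\end{lemma}

\begin{proof}
Let $\pi^*$ be the largest of the $k+p$ numbers. Suppose $\pi_i\ge\pi^*-\varepsilon'$ with $\varepsilon'\ge0$ small, and put $d_j:=\min(\pi^*-\pi'_j,s_0)$. Then $D_{ij}\ge cd_j-C\varepsilon'-\varepsilon$. Averaging over $j$ shows that more than half of the $\pi'_j$ are within $C(\varepsilon+\varepsilon')$ of $\pi^*$. The same holds with rows and columns exchanged.

Start at a row or column attaining $\pi^*$ and use this observation at most twice. We find that more than half of the $\pi_i$ are within $C\varepsilon$ of the maximum. Likewise, more than half are within $C\varepsilon$ of the minimum. Some $\pi_i$ has both properties.
\end{proof}

As a first application, let $z'_{ij}=Z(u_{ij}e^{(\pi_i-\pi'_j)/h})$ be the typical table of some $\bb'\in\NNN(\theta)$. Use Lemma~\ref{lem:max} with $u'=u$, $D=(z'-z)/\zeta$, and $\varepsilon=K\theta$. It follows that there is $\theta_0=\theta_0(K)\le1/8$ such that $\zeta/(2K)\le z'_{ij}\le2K\zeta$ for all $\bb'\in\NNN(\theta_0)$.

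From now on write $z'_{ij}=Z(u'_{ij})$. After decreasing $\theta_0$, we have
\begin{equation}\label{eq:entropy}
-CQ(v)\le g(\bb'-v)-g(\bb')-\log(u')^v\le0
\end{equation}
for $\bb'\in\NNN(\theta_0)$ and balanced $|v|\le\theta_0\bb$. The upper bound is \eqref{eq:tangent}. For the lower bound, subtract from $z'$ the matrix with entries $\gamma_i/p+\gamma'_j/k-\sum_l\gamma_l/(kp)$. This matrix has margins $v$, its entries are at most $z'_{ij}/2$ in absolute value, and the sum of their squares is at most $\zeta hQ(v)$. Taylor's formula finishes the argument, since the second derivative of $(z+1)\log(z+1)-z\log z$ is $-1/(z(1+z))$.

\subsection{Comparison with the typical table}
We can now show that $f$ and $g$ have almost the same increments.

\begin{lemma}\label{lem:one-step}
For $\bb'\in\NNN(\theta_0)$ and integers $0\le t\le h$, we have $(f-g)(\bb'-t\ee_{ij})-(f-g)(\bb')=O(\delta)$.
\end{lemma}

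\begin{proof}
Let $A$ be uniform with margins $\bb'$. The function $\psi(t):=f(\bb'-t\ee_{ij})-f(\bb')$ is concave, and $\EE A_{ij}=\sum_{t\ge1}e^{\psi(t)}$. Apply Lemma~\ref{lem:mixed}(2) at $\bb'-lh\ee_{ij}$ for $-1\le l\le c/\delta$. Together with concavity, this gives
\begin{equation}\label{eq:psi}
\psi(t)\le\tfrac th(\ell_{ij}+C\delta)\ \text{ for }t\ge0,\qquad
\psi(t)\ge\tfrac th\ell_{ij}-C\delta\big(1+\tfrac th\big)^2\ \text{ for }0\le t\le ch/\delta .
\end{equation}
By Lemma~\ref{lem:mixed}(1), we may write $\ell_{ij}=h\log u'_{ij}+\pi_i-\pi'_j+O(\delta)$.

Let $|s|\le s_0$. If $\pi_i-\pi'_j\le s$, then \eqref{eq:psi} gives $\EE A_{ij}\le Z(u'_{ij}e^{(s+C\delta)/h})$. If $\pi_i-\pi'_j\ge s$, then
\[
e^{\psi(t)}\ge(u'_{ij}e^{s/h})^t\big(1-C\delta(1+t/h)^2\big)\qquad\text{for all }t\ge1,
\]
because for large $C$ the right side is negative when $t>ch/\delta$. Summing gives $\EE A_{ij}\ge Z(u'_{ij}e^{s/h})-C\delta\zeta$.

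The matrix $D:=(\EE A-z')/\zeta$ has zero margins. So Lemma~\ref{lem:max} applies with $\varepsilon=C\delta$, and $\ell_{ij}=h\log u'_{ij}+O(\delta)$. Now compare \eqref{eq:psi} with \eqref{eq:entropy}, using $Q(t\ee_{ij})\le2\delta$.
\end{proof}

In the following theorem, $\delta$ is no longer assumed to be small.

\begin{theorem}\label{thm:subtable}
Let $A$ be uniform with $K$-smooth margins, and suppose $r\ge r_0(K)$. For every $\ZZ_{\ge0}$-matrix $B$,
\[
1-C\delta\|B\|-CQ(\partial B)\ \le\ \frac{\PP(A\ge B)}{u^B}\ \le\ e^{C\delta\|B\|}.
\]
\end{theorem}

\begin{proof}
Suppose first that $\delta\le\delta_0$. Put $\Psi(v):=f(\bb-v)-f(\bb)-\log u^v$, and let $v$ be a balanced integer vector with $|v|\le\theta_0\bb/2$. We can reduce $v$ to zero in at most $\|v\|$ balanced moves, each bringing two coordinates closer to zero by the same amount $t\le h$. Each move is $\pm t\ee_{ij}$ or a difference of two such vectors. Lemma~\ref{lem:one-step} and \eqref{eq:entropy} give
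\begin{equation}\label{eq:box}
-C\delta\|v\|-CQ(v)\le\Psi(v)\le C\delta\|v\| .
\end{equation}
Note that $\|\partial B\|\le2\|B\|$. If $\delta\|B\|\le c$, then \eqref{eq:box} applies to $v=\partial B$ and gives the lower bound. Otherwise the lower bound is trivial.

For the upper bound we may assume $v:=\partial B\le\bb$. Put $N:=\lceil4/\theta_0\rceil$. Round each coordinate of $v/N$ up or down so as to obtain a balanced integer vector $v'$, and put $v'':=v-Nv'$. Then $v''$ is supported within the support of $v$, and its coordinates are at most $N$ in absolute value. So \eqref{eq:box} applies to $v''$ and $v''+v'$, and $Q(v'')\le C\delta\|v\|$. Concavity along the line through these two points gives
\[
\Psi(v)\le N\Psi(v''+v')-(N-1)\Psi(v'')\le C\delta\|v\|.
\]

Now suppose that $\delta>\delta_0$. The lower bound is trivial for large $C$. Since $r$ is large, we have $h=1$ and $r\zeta\le C$, so all entries of a table with margins $\bb'\le\bb$ are at most $C$. Let $n'\ge1$ be the total of such a table. We have
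\[
\frac{n'-1}C\,T(\bb'-\ee_{ij})\le\sum_{i',j'}T(\bb'-\ee_{ij}-\ee_{i'j'})=\sum_{i',j'}T(\bb'-\ee_{ij'}-\ee_{i'j})\le\alpha_i\beta_j\,T(\bb').
\]
Since $1\le\alpha_i\beta_j\le K^2n\zeta$, it follows that $T(\bb'-\ee_{ij})/T(\bb')\le C\zeta n/n'$, including when $n'=1$. Remove the $l=\|B\|$ units of $B$ one at a time and use $n(n-1)\cdots(n-l+1)\ge(n/e)^l$. We get $\PP(A\ge B)\le(C\zeta)^l\le C^lu^B$.
\end{proof}

\section{The strand expansion}\label{sec:strands}

We want to compare $\langle\Phi\rangle$ with the number $\Phi(x,y)$. By \eqref{eq:subtable}, Theorem~\ref{thm:subtable} makes this comparison for a single monomial $(XY)^B:=\prod_{i,j}(X_iY_j)^{B_{ij}}$. However, the monomials which dominate $\Phi$ can have $\delta\|B\|\gg1$. We will absorb most of their entries into the series
\[
\mathsf R_i:=\sum_jZ(X_iY_j),\qquad\text{for which}\quad\langle\mathsf R_i\rangle=\alpha_i=\mathsf R_i(x,y).
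\]
We keep the hypotheses of Theorem~\ref{thm:subtable}.

\subsection{Row sum factors}
For a $\ZZ_{\ge0}$-matrix $B$ and $\bl=(l_1,\dots,l_k)\in\ZZ_{\ge0}^k$, define
\[
\varrho(B,\bl):=\frac{\big\langle(XY)^B\prod_i\mathsf R_i^{\,l_i}\big\rangle}{u^B\prod_i\alpha_i^{\,l_i}} .
\]
The factors $\mathsf R_i$ cause an error only when a row is used more than once.

\begin{lemma}\label{lem:plain}
Write $\partial B=(\gamma,\gamma')$. Then $0\le\varrho(B,\bl)\le e^{C\delta\|B\|}$ and
\[
1-\varrho(B,\bl)\le C\delta\|B\|+\frac C{k\zeta h}\sum_j(\gamma'_j)^2+\frac C{p\zeta h}\sum_i\big[\gamma_i(\gamma_i-1)+hl_i\gamma_i+h^2l_i(l_i-1)\big].
\]
\end{lemma}

\begin{proof}
The numerator of $\varrho$ is $\EE[\mathbf 1_{A\ge B}\prod_iS_i]$, where $S_i$ counts sequences of $l_i$ pairs $(j,t)$ with $t\ge1$ such that the matrices $tE_{ij}$ add up to at most $A-B$. A single pair can be chosen in $\alpha_i-\gamma_i$ ways, and pairs in distinct columns do not interact. Hence
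\[
1\ge\frac{S_i}{\alpha_i^{\,l_i}}\ge1-\frac{l_i\gamma_i}{\alpha_i}-\binom{l_i}2\frac1{\alpha_i^2}\sum_j(A-B)_{ij}^2 .
\]
The upper bound on $\varrho$ follows from Theorem~\ref{thm:subtable}. For the lower bound we may assume $\delta\|B\|\le1$. By Theorem~\ref{thm:subtable}, \eqref{eq:u-size}, and \eqref{eq:dichotomy},
\[
\EE\big[\mathbf 1_{A\ge B}(A-B)_{ij}^2\big]=\sum_{t\ge1}(2t-1)\,\PP(A\ge B+tE_{ij})\le Cu^B\sum_{t\ge1}t\,u_{ij}^te^{C\delta\lceil t/h\rceil}\le C\zeta h\,u^B .
\]
Combine this with the bounds on $\PP(A\ge B)$ and with $\alpha_i\asymp p\zeta$. We may replace $\gamma_i^2$ by $\gamma_i(\gamma_i-1)$ in $Q(\partial B)$, since $\sum_i\gamma_i/(p\zeta h)\le\delta\|B\|$.
\end{proof}

\subsection{Configurations and cells}
The factors defining $\Phi$ can be written without negative terms. With $w=w_a/w_{a'}$,
\begin{align}
F_a&=\prod_i\Big(1+(1-e^{-\epsilon_a})Z(X_iw_a)\Big)\cdot\exp\Big(\int_0^{\epsilon_a}\sum_jZ(e^sY_j/w_a)\,ds\Big),\label{eq:F}\\
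G_{a,a'}&=1+(1-e^{-\epsilon_a})(1-e^{-\epsilon_{a'}})\,Z(e^{\epsilon_{a'}}w)\big(1+Z(e^{-\epsilon_a}w)\big).\label{eq:G}
\end{align}
Define $G^+_{a,a'}$ by replacing $Z(e^{-\epsilon_a}w)$ with $Z(e^{\epsilon_a}w)$ in \eqref{eq:G}. Let $\Phi^+$ be the corresponding constant term.

Expand the products and the exponentials, and write each $Z(u)$ as $\sum_{t\ge1}u^t$. We regard a term $u^t$ as a \emph{strand} of length $t$ and the indices $1,\dots,m$ as \emph{hubs}. A term of the expansion is then a \emph{configuration}, which consists of
\begin{itemize}
\item at most one \emph{row strand} from each row $i$ to each hub $a$,
\item at most two strands, called \emph{links}, from each hub $a'$ to each hub $a<a'$, and
\item an ordered list of \emph{column strands} leaving each hub $a$, each with a label $j\in\{1,\dots,p\}$ and a parameter $s\in[0,\epsilon_a]$.
\end{itemize}
The constant term selects the \emph{conservative} configurations, in which the total lengths entering and leaving each hub agree.

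Consider a conservative configuration. At each hub, lay the entering strands end to end in a fixed order. Do the same with the leaving strands, putting the links before the list of column strands. Match the two lines unit by unit. Each unit of a row strand now follows a \emph{route} through zero or more links to a column strand. The units with a given route form an interval, which we call a \emph{cell}. A column strand is \emph{broken} if it contains more than one cell.

For example, suppose $m=1$, the row strands have lengths $3,2$, and the column strands have lengths $1,1,2,1$. The cell lengths are the nonzero entries of
\[
\begin{pmatrix}1&1&1&0\\0&0&1&1\end{pmatrix},
\]
and only the third column strand is broken.

On the line of column strands at hub $a$, let $\SSS_a$ be the set of points where the part of the route before the column strand changes. A column strand is broken exactly when it has a point of $\SSS_a$ in its interior. The set $\SSS_a$ is determined by the row strands and links. The end of a link splits at most one incoming interval, so
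\begin{equation}\label{eq:cuts}
\#\SSS_a\le J+m^2,\qquad\text{where $J$ is the total number of row strands.}
\end{equation}

\subsection{Regrouping}
The \emph{pattern} of a conservative configuration is obtained by recording which routes occur and then forgetting all lengths and column labels. Given the pattern, the cell lengths range freely over the positive integers. Indeed, the overlaps of two compositions of the same integer form a matrix supported on a southeast path with no zero row or column, and each such matrix arises exactly once. Apply this fact at the hubs $m,m-1,\dots,1$ in turn. So each pattern contributes to $\Phi$ a nonnegative multiple of
\[
\prod_{\text{column strands}}\ \sum_{j=1}^p\ \prod_{\text{cells of the strand}}Z(e^\theta X_iY_j).
\]
Here $i$ is the row where the cell starts, and $\theta$ is the sum of the exponents along its route. The contribution to $\Phi^+$ is the same, except that $\theta$ is replaced by a number $\theta^+$ with $|\theta|\le\theta^+\le m\max_a\epsilon_a$.

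For each unbroken strand we split off a row sum factor:
\begin{equation}\label{eq:split}
\sum_jZ(e^\theta X_iY_j)=e^\theta\,\mathsf R_i+\sum_j\sum_{t\ge2}(e^{\theta t}-e^\theta)(X_iY_j)^t .
\end{equation}
In $\Phi^+$, this amounts to \emph{marking} an unbroken strand of length $t$ with probability $1-e^{-\theta^+(t-1)}$. Call a column strand \emph{plain} if it is neither broken nor marked. Let $l_i$ count the plain strands whose cell starts in row $i$. Let $B_{ij}$ be the total length of the cells which start in row $i$ and lie in non-plain strands with label $j$.

\begin{proposition}\label{prop:regroup}
Suppose $\Phi^+(x,y)<\infty$, and let $\nu$ be the measure on marked conservative configurations given by its terms. Then
\[
|\langle\Phi\rangle-\Phi(x,y)|\le\int|\varrho(B,\bl)-1|\,d\nu .
\]
Moreover, condition $\nu$ on the pattern, on which strands are plain, and on the labels and cell lengths of the other column strands. Then the plain strands are independent, and one starting in row $i$ has label $j$ and length $t$ with probability $u_{ij}^t/\alpha_i$.
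\end{proposition}

\begin{proof}
After applying \eqref{eq:split}, both $\Phi$ and $\Phi^+$ are combinations of the series $(XY)^B\prod_i\mathsf R_i^{\,l_i}$, indexed by the data being conditioned on. Since $e^\theta\le e^{\theta^+}$ and $|e^{\theta t}-e^\theta|\le e^{\theta^+t}-e^{\theta^+}$, each coefficient in $\Phi$ is bounded in absolute value by the corresponding coefficient in $\Phi^+$. This proves the inequality. The second claim follows by expanding the factors $\mathsf R_i(x,y)$.
\end{proof}

\section{Laplace transforms and the Airy limit}\label{sec:airy}

Fix an admissible sequence and numbers $t_1,\dots,t_m>0$, and take $n$ large. Put
\[
\epsilon_a:=t_a/\sigma,\qquad\Lambda:=\sigma/M,\qquad \bar J:=\frac1\sigma\sum_i\xi_i,\qquad L:=\frac1\sigma\sum_j\eta_j .
\]
By assumption $\Lambda/\log n\to\infty$. Put $x_*:=\max_ix_i$ and $y_*:=\max_jy_j$. After transposing if necessary, we may assume $y_*\le x_*$.

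\begin{lemma}\label{lem:scales}
We have $x_i\asymp x_*$, $y_j\asymp y_*$, $1+\eta_j\asymp h$, and $\sigma^3\asymp\sum_i\xi_i(1+\xi_i)^2$. Moreover, $r\to\infty$, the numbers $h,\sigma,L$ are at most $n^{C}$, and
\[
\bar J,L\ge c\Lambda^2,\qquad p\zeta h\asymp x_*W,\qquad Lh/\sigma\le C\bar J,\qquad \delta y_*\bar J\le C/\Lambda .
\]
\end{lemma}

\begin{proof}
By \eqref{eq:u-size} we have $x_i\asymp x_*$, $y_j\asymp y_*$, and $x_*y_*\asymp\zeta/h$. Also $1-x_i$ and $1-y_j$ are at most $1-u_{ij}\le C/h$. Since $y_*^2\le x_*y_*\le1-c/h$, we get $1+\eta_j\asymp h$. Now \eqref{eq:gauge} gives $ckx_*h^2\le W\asymp py_*h^2$. Hence $k\le Cp$, so $r\asymp k$, and $p\zeta h\asymp x_*W$.

Next, $\sigma^3=\sum_i\xi_i(1+\xi_i)^2+\sum_j\eta_j^2(1+\eta_j)$. The second sum is at most $ChW$, which is at most $C$ times the first. Thus $\sigma^3\le CMW$. Together with $W\le M\sigma\min(\bar J,L)$, this gives $\bar J,L\ge c\Lambda^2$. It follows that $k\ge\Lambda\bar J\to\infty$. The polynomial bounds follow from $W\le Cph^2$ and $M\le1+\sqrt W$. Finally,
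\[
\frac{Lh}\sigma\asymp\frac W{\sigma^2}\le\frac{\bar J}\Lambda
\qquad\text{and}\qquad
\delta y_*\bar J\le\frac{Ch}{k\zeta}\,y_*\,\frac{kx_*M}\sigma\le\frac C\Lambda.\qedhere
\]
\end{proof}

\subsection{Random configurations}
Set $X=x$, $Y=y$, and $w_a=e^{\rho_a/\sigma}$, where $\rho_a:=2a(t_1+\dots+t_m)$. The series $\prod_aF_a\prod_{a<a'}G^+_{a,a'}$ then converges, and $G^+_{a,a'}\le C$. Dividing its terms by their sum gives a probability measure $\mathbf P$ on all configurations, with expectation $\mathbf E$. By \eqref{eq:F}, the links and the following objects are all independent.
\begin{itemize}
\item The row strand from $i$ to $a$ is present with probability $\asymp\xi_i/\sigma=o(1)$. Its length is geometric with a ratio $u$ such that $u\asymp x_i$ and $1-u\asymp1/(1+\xi_i)$.
\item The list at hub $a$ consists of a Poisson number, with mean $\asymp L$, of i.i.d.\ column strands. Given its label and parameter, each has geometric length with a ratio $u$ such that $u\asymp y_*$ and $1-u\asymp1/h$.
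\end{itemize}
We generate each list by concatenating two independent \emph{half-lists}, each with half of the Poisson mean.

A geometric variable $t\ge1$ with ratio $u$ satisfies, for $|\phi|\le\pi$,
\[
\mathbf E[1-\cos\phi t]=\frac{(1+u)(1-\cos\phi)}{(1-u)^2+2u(1-\cos\phi)}\asymp\min\Big(1,\frac{\phi^2}{(1-u)^2}\Big).
\]
The characteristic function of the total length of the row strands at a hub therefore has modulus at most
\begin{equation}\label{eq:char}
\exp\Big(-\frac c\sigma\sum_i\xi_i\min\big(1,\phi^2(1+\xi_i)^2\big)\Big)\le\exp\big(-c\min(\Lambda^2,\sigma^2\phi^2)\big).
\end{equation}
Since $e^{-c\Lambda^2}$ is smaller than any power of $1/n$, Fourier inversion gives
\begin{equation}\label{eq:row-local}
\max_N\mathbf P(\text{the row strands at hub $a$ have total length }N)\le C/\sigma .
\end{equation}
This remains true if one row is omitted, or if the probabilities of presence are changed by bounded factors.

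Similarly, the total length of a half-list at hub $a$ has characteristic function of modulus at most $\exp(-cL\min(1,h^2\phi^2))$. So its law $P'_a$ satisfies $\max P'_a\le C/(h\sqrt L)$. The law $P_a=P'_a*P'_a$ of the total length of the whole list has variance $O(h^2L)$. By the Cauchy--Schwarz inequality, $\sum_NP_a(N)^{1/2}\le C(h\sqrt L)^{1/2}$. Hence
\begin{equation}\label{eq:col-local}
\sum_N\big(P_a(N)\max P'_a\big)^{1/2}\le C .
\end{equation}

We first evaluate $\Phi(x,y)$. This is the usual saddle point computation for a Schur measure.

\begin{lemma}\label{lem:saddle}
The normalizing constant of $\mathbf P$ is $O(e^{\mu\sum_a\epsilon_a})$. Moreover, $\sigma^me^{-\mu\sum_a\epsilon_a}\Phi(x,y)$ converges to a finite limit which depends only on $t_1,\dots,t_m$.
\end{lemma}

\begin{proof}
Put $\Theta(\tau):=\sum_iZ(x_ie^\tau)+\sum_jZ(y_je^{-\tau})$. Then $\log F_a=\int_0^{\epsilon_a}\Theta(\tau-s)\,ds$ at $w_a=e^\tau$. By \eqref{eq:gauge} and Definition~\ref{def:main},
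\[
\Theta(\tau)=\mu+\sigma^3\tau^2+O(M\sigma^3|\tau|^3)\qquad\text{for }|\tau|\le c/M.
\]
At $w_a=e^{\omega_a/\sigma}$ we thus have $e^{-\mu\epsilon_a}F_a\to\exp\big((\omega_a^3-(\omega_a-t_a)^3)/3\big)$, locally uniformly in $\omega_a$. This proves the first claim.

Write the constant term as an integral over the circles $|w_a|=e^{\rho_a/\sigma}$, on which $|G_{a,a'}|\le C$. By \eqref{eq:char}, the region where some $|\operatorname{Im}\omega_a|>\Lambda$ is negligible, and dominated convergence applies on the rest. The limit is
\[
\int_{\operatorname{Re}\omega_a=\rho_a}\ \prod_{a<a'}\frac{(\omega_{a'}-\omega_a)(\omega_{a'}-\omega_a+t_a-t_{a'})}{(\omega_{a'}-\omega_a+t_a)(\omega_{a'}-\omega_a-t_{a'})}\ \prod_ae^{(\omega_a^3-(\omega_a-t_a)^3)/3}\,\frac{d\omega_a}{2\pi\mathrm i}.\qedhere
\]
\end{proof}

\subsection{The transfer lemma}
We next show that few strands fail to be plain. \emph{Flag} each column strand of length $t$ independently with probability $\min(1,(t-1)m\max_a\epsilon_a)$. We may couple marks and flags so that every marked strand is flagged.

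\begin{lemma}\label{lem:broken}
Lay a half-list end to end starting at $0$, and let $\SSS$ be a fixed finite set of integers. Let $V$ be the sum of $\lceil t/h\rceil$ over the lengths $t$ of the strands which are flagged or have a point of $\SSS$ in their interior. For each fixed $C_0$ there is $C$ such that, for large $n$,
\[
\mathbf E\,e^{C_0\delta V}\le\exp\big(C\delta y_*(\#\SSS+\bar J)\big).
\]
\end{lemma}

\begin{proof}
Put $\varphi(t):=e^{2C_0\delta\lceil t/h\rceil}-1$. By \eqref{eq:dichotomy}, either $\delta$ is small, or $h=1$ and $y_*$ is small. In both cases the length $t$ of one strand satisfies
\begin{equation}\label{eq:one-strand}
\mathbf E\big[(1+t/h)\,\varphi(t)\,\mathbf 1_{t\ge2}\big]\le C\delta y_* .
\end{equation}
By the Cauchy--Schwarz inequality, it suffices to bound $\mathbf E\prod(1+\varphi(t))$ for the two kinds of strand separately. The flagged strands form a Poisson process. Their product has expectation at most $\exp(C\delta y_*Lh/\sigma)\le\exp(C\delta y_*\bar J)$.

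For the other kind, extend the half-list to an infinite i.i.d.\ sequence. Expand the product as a sum over sets of strands, and assign to each chosen strand the first point of $\SSS$ in its interior. A strand has length at least $h$ with probability at least $c$, so any interval of length $t$ contains $O(1+t/h)$ endpoints of strands in expectation. By \eqref{eq:one-strand}, the strand with a given point in its interior therefore contributes at most $C\delta y_*$ in expectation, wherever the sequence starts. Now use the strong Markov property at the right endpoint of each chosen strand. A given set of $l$ assigned points contributes at most $(C\delta y_*)^l$, and the total is at most $(1+C\delta y_*)^{\#\SSS}$.
\end{proof}

The following lemma shows that fixing the margins does not change the limit in Lemma~\ref{lem:saddle}.

\begin{lemma}\label{lem:transfer}
We have $\langle\Phi\rangle-\Phi(x,y)=o\big(\sigma^{-m}e^{\mu\sum_a\epsilon_a}\big)$.
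\end{lemma}

\begin{proof}
Let $\mathcal F$ be the event that the configuration is conservative. By Proposition~\ref{prop:regroup} and Lemma~\ref{lem:saddle}, it suffices to prove that $\mathbf E[\,|\varrho(B,\bl)-1|\,\mathbf 1_{\mathcal F}]=o(\sigma^{-m})$.

The number of column strands with label $j$ is Poisson with mean $O(\eta_j/\sigma)=o(1)$. Their total length thus exceeds $sh$ with probability at most $Ce^{-cs}$. Let $\mathcal B$ be the event that this total exceeds $C_1h\log n$ for some $j$. For a large constant $C_1$ we have $\mathbf P(\mathcal B)=o(\sigma^{-m})$. Outside $\mathcal B$ we have $\sum_j(\gamma'_j)^2/(k\zeta h)\le C_1\delta\|B\|\log n$. Put $\chi(s):=e^s-1+\min(1,s\log n)$. Since $1-\varrho\le1$, Lemma~\ref{lem:plain} gives
\begin{equation}\label{eq:three}
|\varrho-1|\le\mathbf 1_{\mathcal B}+\frac C{p\zeta h}\sum_i\big[\gamma_i(\gamma_i-1)+hl_i\gamma_i+h^2l_i(l_i-1)\big]+\chi(C\delta\|B\|).
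\end{equation}
It remains to treat the last two terms.

\emph{The middle term.} Let $\Gamma_i$ be the total length of the row strands leaving row $i$. On $\mathcal F$, it is $\gamma_i$ plus the lengths of $l_i$ plain strands. By Proposition~\ref{prop:regroup}, these lengths are conditionally independent with mean $\sum_jz_{ij}(1+z_{ij})/\alpha_i\ge ch$. So the $i$th bracket in \eqref{eq:three} is at most $C$ times the conditional expectation of $\Gamma_i(\Gamma_i-1)$.

Given the strands leaving row $i$, the event $\mathcal F$ has probability at most $C\sigma^{-m}$, by \eqref{eq:row-local} for the other rows. Also $\mathbf E\,\Gamma_i(\Gamma_i-1)\le C\xi_i^2(1+\xi_i)/\sigma$ and $\xi_i\le x_*M$. By Lemma~\ref{lem:scales}, the middle term contributes at most
\[
\frac{C\sigma^{-m}}{x_*W}\sum_i\frac{\xi_i^2(1+\xi_i)}\sigma\le\frac{C\sigma^{-m}}\Lambda .
\]

\emph{The last term.} Condition on the row strands and links. Then $\mathcal F$ says that the list at each hub $a$ has total length $N_a$, where $N_a$ is the total length of the row strands at $a$ plus the net length entering through links. We may assume that all $N_a\ge0$. The sets $\SSS_a$ are then determined.

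Measure the first half-list at hub $a$ from the left end of $[0,N_a]$, and measure the second, in reverse order, from the right end. For each of the $2m$ half-lists, let $V$ be the variable of Lemma~\ref{lem:broken} formed with $\SSS_a$ or $N_a-\SSS_a$ respectively. Put $V':=V+y_*\#\SSS_a$. This depends only on that half-list and its flags.

Cutting a strand at one point increases the sum of the numbers $\lceil t/h\rceil$ by at most $1$, and does not change it if $h=1$. If $h>1$, then $y_*\ge1/2$. So on $\mathcal F$ we have $\|B\|\le\sum V'$, and hence $\chi(C\delta\|B\|)\le\sum\chi(2mC\delta V')$, where the sums run over the half-lists.

Fix one half-list, at hub $a$, and write $\chi_0:=\chi(2mC\delta V')$. We have $\chi(s)^2\le C(e^{2s}-1)\log n$. By Lemma~\ref{lem:broken}, \eqref{eq:cuts}, and the bound $\delta y_*\bar J\le C/\Lambda$, the conditional expectation of $\chi_0^2$ is at most
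\[
C\log n\,\Big(\exp\Big(\frac C\Lambda\big(1+J/\bar J\big)\Big)-1\Big)\le\frac{C\log n}\Lambda\,e^{J/\bar J}.
\]
Let $\Sigma$ be the total length of this half-list. The other half-list at $a$ completes it to length $N_a$ with probability $P'_a(N_a-\Sigma)$. The mean square of this probability is at most $P_a(N_a)\max P'_a$. By the Cauchy--Schwarz inequality, the conditional expectation of $\chi_0\mathbf 1_{\mathcal F}$ is at most
\[
C\Big(\frac{\log n}\Lambda\Big)^{1/2}e^{J/\bar J}\,\big(P_a(N_a)\max P'_a\big)^{1/2}\prod_{a'\ne a}P_{a'}(N_{a'}).
\]
Now average over the row strands, keeping the links fixed. We have $\mathbf Ee^{J/\bar J}\le C$. Weighting by $e^{J/\bar J}$ keeps the row strands independent and changes their probabilities of presence by bounded factors. So by \eqref{eq:row-local}, each value of $(N_1,\dots,N_m)$ receives weight at most $C\sigma^{-m}$. Summing over these values with \eqref{eq:col-local} gives
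\[
\mathbf E[\chi_0\mathbf 1_{\mathcal F}]\le C(\log n/\Lambda)^{1/2}\sigma^{-m}=o(\sigma^{-m}).\qedhere
\]
\end{proof}

\subsection{The limit theorem}
We now pass from Laplace transforms to distributions.

\begin{theorem}\label{thm:main}
Let $(\alpha,\beta)$ run through an admissible sequence of margins, and let $A\in\CCC_{\alpha,\beta}$ be uniformly random. For every fixed $l$,
\[
\Big(\frac{\lambda_1(A)-\mu}\sigma,\dots,\frac{\lambda_l(A)-\mu}\sigma\Big)\ \Longrightarrow\ (\mathfrak a_1,\dots,\mathfrak a_l).
\]
In particular, $(\zigzag(A)-\mu)/\sigma$ converges in distribution to $\TW$.
\end{theorem}

\begin{proof}
Put $\tilde\lambda_i:=(\lambda_i(A)-i+1-\mu)/\sigma$, so that $\EEE_{t/\sigma}(\lambda(A))=(1-e^{-t/\sigma})e^{t\mu/\sigma}\sum_ie^{t\tilde\lambda_i}$. By Proposition~\ref{prop:moments} and Lemmas~\ref{lem:saddle} and~\ref{lem:transfer}, the expectation
\begin{equation}\label{eq:laplace}
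\EE\prod_{a=1}^m\sum_{i\ge1}e^{t_a\tilde\lambda_i}
\end{equation}
converges for all $t_1,\dots,t_m>0$. The limit is finite and is the same for every admissible sequence.

Let $\pi_m$ be the expected counting measure of the points $(\tilde\lambda_{i_1},\dots,\tilde\lambda_{i_m})\in\mathbb R^m$, with repeated indices allowed. Then \eqref{eq:laplace} is the Laplace transform of $\pi_m$. By the continuity theorem for moment generating functions, the finite measures $e^{s_1+\dots+s_m}\pi_m(ds)$ converge weakly to a limit which does not depend on the sequence. Put $N(s):=\#\{i:\tilde\lambda_i>s\}$. For $s_1,\dots,s_m$ outside a fixed countable set, it follows that
\[
\EE\big[N(s_1)\cdots N(s_m)\big]=\pi_m\Big(\prod_a(s_a,\infty)\Big)
\]
converges to a finite limit which does not depend on the sequence.

The margins $\alpha=\beta=(1^n)$ have $x_i=y_j=(n+1)^{-1/2}$. They are admissible, with $\mu=2\sqrt n+O(1)$ and $\sigma\sim n^{1/6}$. For these margins, Theorem~\ref{thm:plancherel} shows that the $N(s)$ converge jointly in distribution to the Airy counts. Their moments of every order are bounded, so the moments converge as well.

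Thus for every admissible sequence, the joint moments of the $N(s)$ converge to those of the Airy counts. The latter have exponential moments and so are determined by their moments. Hence the $N(s)$ converge jointly in distribution. The theorem follows, since $\tilde\lambda_i>s$ if and only if $N(s)\ge i$, and $\sigma\to\infty$.
\end{proof}

\section{Explicit margins}\label{sec:explicit}

\subsection{A criterion for admissibility}
The following condition does not refer to the typical table.

\begin{proposition}\label{prop:criterion}
Fix $K\ge1$, and let $k,p\to\infty$ with $\log n=o(\min(k,p)^{1/3})$. Suppose that $\max\alpha\le K\min\alpha$ and $\max\beta\le K\min\beta$. Suppose also that at least $k/K$ parts of $\alpha$ equal $\max\alpha$ and at least $p/K$ parts of $\beta$ equal $\max\beta$. Then the sequence is admissible.
\end{proposition}

\begin{proof}
The number $x_i$ is an increasing function of $\alpha_i$, and $y_j$ is an increasing function of $\beta_j$. So the largest entry of the typical table occurs at least $k/K$ times in one column, and is therefore at most $K^2\zeta$. Every row and column contains an entry which is at least $\zeta/K$. With $x_*=\max_i x_i$ and $y_*=\max_j y_j$, we obtain
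\[
x_iy_j=\frac{(x_iy_*)(x_*y_j)}{x_*y_*}\ge\frac{Z^{-1}(\zeta/K)^2}{Z^{-1}(K^2\zeta)} .
\]
The right side is at least $c\zeta$ if $\zeta\le1$, and at least $(1+C/\zeta)^{-1}$ if $\zeta\ge1$. In both cases $z_{ij}\ge c\zeta$, so the margins are smooth.

Next, $\sigma^3\ge(k/K)\max_i\xi_i^3$ and $\sigma^3\ge(p/K)\max_j\eta_j^3$. The identity
\begin{equation}\label{eq:triangle}
\xi_i\eta_j=z_{ij}(1+\xi_i+\eta_j)
\end{equation}
gives $\sigma^6\ge W^2\ge\sum_{i,j}\xi_i\eta_j\ge n$. Hence $M/\sigma\le C\min(k,p)^{-1/3}+n^{-1/6}$.
\end{proof}

\begin{corollary}\label{cor:examples}
The conclusion of Theorem~\ref{thm:main} holds in each of the following cases, with the stated centering and scaling.
\begin{enumerate}
\item $\alpha=(d_1^{\,k})$ and $\beta=(d_2^{\,p})$, where $k,p\to\infty$ and $\log n=o(\min(k,p)^{1/3})$. With $s:=\sqrt{n+d_1d_2}$,
\[
\mu=d_1+d_2+2s,\qquad\sigma^3=s(d_1+s)^2(d_2+s)^2/n^2 .
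\]
\item $\alpha=(d^k)$ and $\beta=(1^{kd})$, where $k\to\infty$ and $\log d=o(k^{1/3})$. The centering is $d+2\sqrt{kd}$ and the scaling is $(kd)^{1/6}(1+\sqrt{d/k})^{2/3}$.
\item $\alpha=\beta=(d,\dots,d,d')$, where $d$ is fixed, $1\le d'\le d$, and $n\to\infty$. The centering is $2\sqrt n$ and the scaling is $n^{1/6}$.
\end{enumerate}
\end{corollary}

\begin{proof}
Proposition~\ref{prop:criterion} applies in each case. In (1), the numbers $\xi_i=(d_2+s)/k$ and $\eta_j=(d_1+s)/p$ satisfy \eqref{eq:gauge}, and satisfy \eqref{eq:triangle} with $z_{ij}=\zeta$. This gives the formulas. Case (2) is (1) with $d_1=d$ and $d_2=1$. The stated scaling is asymptotic to $\sigma$, and the stated centering differs from $\mu$ by $O(1+\sqrt{d/k})=o(\sigma)$. In (3), symmetry gives $\xi_i=\eta_i=O(n^{-1/2})$. Summing \eqref{eq:triangle} gives $(\sum_i\xi_i)^2=n+O(\sqrt n)$, so $\mu=2\sqrt n+O(1)$ and $\sigma\sim n^{1/6}$.
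\end{proof}

Case (3) is the family proposed in \cite{OR}. In case (2), $\zigzag(A)$ is the length of the longest weakly increasing subsequence of a random word containing each of $k$ letters exactly $d$ times. Gerin \cite{Gerin} suggested that the fluctuations have order $(kd)^{1/6}$ when $d$ does not grow too quickly. Within the range of (2), this holds precisely when $d=O(k)$.

\subsection{Magic squares and the Birkhoff polytope}
For square tables with constant margins, a rounding argument removes the bound on $n$.

\begin{corollary}\label{cor:magic}
The convergence \eqref{eq:intro-magic} holds for every sequence $d=d(k)\ge1$. The convergence \eqref{eq:intro-birkhoff} holds for a uniformly random doubly stochastic matrix $D$.
\end{corollary}

\begin{proof}
For $d\le k^6$, \eqref{eq:intro-magic} is Corollary~\ref{cor:examples}(1). Suppose $d\ge k^6$. Add to $A$ an independent real matrix with zero margins whose northwest $(k-1)\times(k-1)$ entries are independent and uniform on $[0,1)$. This changes each entry by at most $k^2$, and so changes the zigzag number by $O(k^3)$.

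The sum is uniformly distributed on a subset of the affine space of matrices with line sums $d$. This subset contains all such matrices with entries $\ge k^2$, and is contained in the set of those with entries $\ge-k^2$. These two sets are translates of the Birkhoff polytope dilated by $d-k^3$ and $d+k^3$. Comparing volumes shows that the sum is within total variation distance $O(k^5/d)=o(1)$ of $dD$.

In this range $\mu=4d+O(k)$ and $\sigma\sim2^{4/3}dk^{-2/3}\gg k^3$. So for any sequence $d\ge k^6$, the statements \eqref{eq:intro-magic} and \eqref{eq:intro-birkhoff} are equivalent. Taking $d=k^6$ proves \eqref{eq:intro-birkhoff}, and the remaining cases of \eqref{eq:intro-magic} follow.
\end{proof}

Corollary~\ref{cor:magic} also applies to random unitary matrices. Let $e_d(U)$ be the $d$th elementary symmetric function of the eigenvalues of a Haar-distributed $U\in U(N)$. Orthogonality of characters and \eqref{eq:hilb} show that $\EE|e_d(U)|^{2k}$ counts the $k\times k$ magic squares with line sum $d$ and zigzag number at most $N$. Diaconis and Gamburd \cite{DG} showed that this moment is the number of all such squares when $N\ge kd$. By \eqref{eq:intro-magic}, their formula holds asymptotically as $k\to\infty$ if and only if $(N-\mu)/\sigma\to+\infty$, where $\mu=2d+2\sqrt{d(k+d)}$.

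\section{Future directions}\label{sec:future}

\subsection{Arbitrary margins}
Our proof relies on smoothness throughout. The factor $\log n$ is used only to discard events of very small probability. We expect that neither is needed.

\begin{conjecture}
The conclusion of Theorem~\ref{thm:main} holds for every sequence of margins with $M=o(\sigma)$.
\end{conjecture}

When a bounded number of the $\xi_i$ are of order $\sigma$, the independent model suggests the deformed laws of Baik, Ben Arous, and P\'ech\'e \cite{BBP}. It would be interesting to prove this for contingency tables.

\subsection{Log-concavity}
Oh and Rhoades conjecture that the coefficients of \eqref{eq:hilb} are log-concave for all margins. Li \cite{Li} recently proved the case $\alpha=\beta=(1^n)$, which was conjectured by Chen. Our methods do not settle the general case. Combined with Theorem~\ref{thm:main}, the conjecture would give a local limit theorem for the dimensions of the individual graded pieces of $R_{\alpha,\beta}$. Can such a local theorem be proved directly?

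\begin{thebibliography}{99}

\bibitem{Aggarwal} A.~Aggarwal. Correlation functions of the Schur process through Macdonald difference operators. \emph{J. Combin. Theory Ser. A}, 131, 2015.

\bibitem{Ahn} A.~Ahn. Airy point process via supersymmetric lifts. {\tt arXiv:2009.06839}.

\bibitem{BBP} J.~Baik, G.~Ben Arous, and S.~P\'ech\'e. Phase transition of the largest eigenvalue for nonnull complex sample covariance matrices. \emph{Ann. Probab.}, 33, 2005.

\bibitem{BDJ} J.~Baik, P.~Deift, and K.~Johansson. On the distribution of the length of the longest increasing subsequence of random permutations. \emph{J. Amer. Math. Soc.}, 12, 1999.

\bibitem{BPZ} Z.~Bao, G.~Pan, and W.~Zhou. Tracy--Widom law for the extreme eigenvalues of sample correlation matrices. \emph{Electron. J. Probab.}, 17, 2012.

\bibitem{Barvinok} A.~Barvinok. What does a random contingency table look like? \emph{Combin. Probab. Comput.}, 19, 2010.

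\bibitem{BH} A.~Barvinok and J.~A. Hartigan. An asymptotic formula for the number of non-negative integer matrices with prescribed row and column sums. \emph{Trans. Amer. Math. Soc.}, 364, 2012.

\bibitem{BMM} S.~Bobkov, A.~Marsiglietti, and J.~Melbourne. Concentration functions and entropy bounds for discrete log-concave distributions. \emph{Combin. Probab. Comput.}, 31, 2022.

\bibitem{BC} A.~Borodin and I.~Corwin. Macdonald processes. \emph{Probab. Theory Related Fields}, 158, 2014.

\bibitem{BOO} A.~Borodin, A.~Okounkov, and G.~Olshanski. Asymptotics of Plancherel measures for symmetric groups. \emph{J. Amer. Math. Soc.}, 13, 2000.

\bibitem{CDS} S.~Chatterjee, P.~Diaconis, and A.~Sly. Properties of uniform doubly stochastic matrices. {\tt arXiv:1010.6136}.

\bibitem{CI} P.~Csikv\'ari and A.~Imolay. Covers, orientations and factors. \emph{Electron. J. Combin.}, 27, 2020.

\bibitem{DG} P.~Diaconis and A.~Gamburd. Random matrices, magic squares and matching polynomials. \emph{Electron. J. Combin.}, 11(2), 2004.

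\bibitem{Gerin} L.~Gerin. The Ulam--Hammersley problem for multiset permutations. {\tt arXiv:2301.02557}.

\bibitem{JohShape} K.~Johansson. Shape fluctuations and random matrices. \emph{Comm. Math. Phys.}, 209, 2000.

\bibitem{JohPlanch} K.~Johansson. Discrete orthogonal polynomial ensembles and the Plancherel measure. \emph{Ann. of Math.}, 153, 2001.

\bibitem{LMY} J.~Leake and M.~Mohammadi Yekta. Log-concavity and approximate counting for totally unimodular polytopes. Preprint, 2026. {\tt arXiv:2609.39917}.

\bibitem{Li} Y.~Li. Log-concavity of longest increasing subsequence. Preprint, 2026. {\tt arXiv:2610.36483}.

\bibitem{LW} A.~Liebenau and N.~Wormald. Asymptotic enumeration of graphs by degree sequence, and the degree sequence of a random graph. \emph{J. Eur. Math. Soc.}, 26, 2024.

\bibitem{LyuM} H.~Lyu and S.~Mukherjee. Large random matrices with given margins. {\tt arXiv:2407.14942}.

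\bibitem{OR} J.~Oh and B.~Rhoades. Zigzags, contingency tables, and quotient rings. arXiv preprint, March 2025.

\bibitem{OkPerm} A.~Okounkov. Random matrices and random permutations. \emph{Int. Math. Res. Not.}, 2000.

\bibitem{OkWedge} A.~Okounkov. Infinite wedge and random partitions. \emph{Selecta Math.}, 7, 2001.

\bibitem{PY} N.~Pillai and J.~Yin. Edge universality of correlation matrices. \emph{Ann. Statist.}, 40, 2012.

\bibitem{Soshnikov} A.~Soshnikov. Universality at the edge of the spectrum in Wigner random matrices. \emph{Comm. Math. Phys.}, 207, 1999.

\end{thebibliography}

\end{document}
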